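\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{qn}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\MMR}{\mathrm{MMR}}
\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\eu}{\mathbf{e}}
\newcommand{\arc}{\mathfrak{a}}
\newcommand{\qbin}[2]{\begin{bmatrix}{#1}\\ {#2}\end{bmatrix}}

\title{Flow loops and open books}
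\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Park attached to each fibered link a series that counts the closed orbits of a flow transverse to the fibers, weighted by their linking numbers.
He conjectured that it resums the Melvin--Morton--Rozansky expansion of the colored Jones polynomials, and proved this for braid-homogeneous knots.
We prove the conjecture for all fibered links, and more generally for every fibration of a link exterior.
In particular, the expansion of every fibered knot resums to a series with coefficients in $\mathbb{Z}[q^{\pm1}]$, whose leading term is determined by the genus and the Hopf invariant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Alexander polynomial of a fibered knot $K$ has a dynamical meaning.
The complement of $K$ carries a flow transverse to the fibers, and the Lefschetz formula identifies $(1-x)/\Delta_K(x)$, up to a monomial, with a signed count of finite collections of closed orbits.

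The colored Jones polynomials are built from quite different material, a knot diagram and an $R$-matrix, but they have the same classical limit.
By work of Melvin and Morton \cite{MM95}, Bar-Natan and Garoufalidis \cite{BG}, and Rozansky \cite{Roz}, the $n$-colored Jones polynomial, normalized to be $1$ on the unknot, is obtained by putting $q=e^\hbar$ and $x=q^n$ in the \emph{MMR expansion}
\[
\MMR_K(\hbar,x)=\sum_{d\geq0}\frac{P_d(x)}{\Delta_K(x)^{2d+1}}\,\hbar^d,
\qquad P_0=1,\quad P_d\in\mathbb{Q}[x+x^{-1}].
\]

\begin{qn}\label{qn}
For a fibered knot, does the whole MMR expansion count closed orbits?
\end{qn}

Two lines of work bear on this question.
On the algebraic side, Gukov and Manolescu \cite{GM} predicted that $(x^{1/2}-x^{-1/2})\MMR_K$, expanded at $x=0$, can be resummed into a series $\widehat Z(x,q)$ with integer coefficients, the \emph{BPS $q$-series}.
Park \cite{ParkInv} constructed this series by an inverted state sum, which converges for homogeneous braids and for certain other diagrams, called nice.
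Orland, San Mart\'in Su\'arez, Saunders-A'Court and Svoboda \cite{OSSS} found nice diagrams for all fibered knots with at most $12$ crossings.
Passaro and San Mart\'in Su\'arez \cite{PS} showed that a link can have several such series, conjecturally one for each fibered face.

On the geometric side, open string theory suggests that $\widehat Z$ counts holomorphic curves \cite{EGGKPS}, and for a fibered knot these curves correspond to flow loops \cite{CEL}.
Park \cite{Park} made this into an elementary invariant $\Phi(x,q)$, in which a collection of closed orbits is weighted by $q$ raised to its self-linking number.
He proposed the following answer to Question~\ref{qn}.

\begin{conj}[{\cite[Conj.~1.3]{Park}}]\label{conj}
For every fibered link, the flow loop count $\Phi$ resums the MMR expansion, up to a signed monomial.
In particular it agrees with $\widehat Z$, up to such a monomial, whenever an inverted state sum for $\widehat Z$ is available.
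\end{conj}

The main theorem of \cite{Park} is the case of braid-homogeneous knots.
Its proof matches two state sums term by term, and so it needs a diagram adapted to the fibration.
An approach to further knots through braided open books is announced there; whether every fibered link admits such a description is itself a long-standing question (see \cite{BH}).

In this paper we prove Conjecture~\ref{conj} in full.
We do not look for a good diagram.
We keep the link fixed, regard it as a closed braid in an auxiliary open book, and change that open book step by step.

\subsection*{Summary of main results}

For an oriented link $L$, let $|L|$ be the number of components and let $\Lambda(L)=\sum_{i<j}\lk(L_i,L_j)$.
If $\Delta_L\neq0$, let $Z_L$ be Rozansky's multivariable MMR expansion \cite{RozLinks}, normalized as in Section~\ref{subsec:MMR}.
It is a power series in $\hbar$ whose coefficients are rational functions, and $Z_K=(x^{1/2}-x^{-1/2})\MMR_K$ for a knot.
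A fibration $\pi$ of the exterior of $L$ has a flow loop count $\Phi_{L,\pi}$ and a relative Euler class $\eu\in H_1(S^3\setminus L)$.
In the statements below $q=e^\hbar$, and rational functions are expanded in monomials of increasing $\pi$-degree.

\begin{mainthm}\label{thm:A}
Conjecture~\ref{conj} holds for every fibered link.
More precisely, if $L$ has fiber surface $\Sigma$, fibration $\pi$ and Hopf invariant $\lambda$, then
\[
Z_L=(-1)^{|L|+\lambda}\,q^{\frac{b_1(\Sigma)-\Lambda(L)}{2}-\lambda}\,x^{-\eu/2}\,\Phi_{L,\pi}.
\]
For a fibered knot $K$ of genus $g$, this reads
\[
(x^{\frac12}-x^{-\frac12})\,\MMR_K(\hbar,x)=(-1)^{1+\lambda}\,q^{g-\lambda}\,x^{g-\frac12}\,\Phi_{K}(x,q).
\]
\end{mainthm}

\begin{cor}\label{cor}
Let $K$ be a fibered knot of genus $g$ and Hopf invariant $\lambda$.
\begin{enumerate}
\item In the expansion of $\MMR_K$ at $x=0$, the coefficient of each power of $x$ lies in $\mathbb{Z}[q^{\pm1}]$.
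\item The resulting resummation of $Z_K$ has leading term $(-1)^{1+\lambda}q^{g-\lambda}x^{g-1/2}$. Consequently
\[
P_d(x)=\frac{(g-\lambda)^d}{d!}\,x^{-2gd}+\text{higher powers of }x\qquad(d\geq0).
\]
\end{enumerate}
\end{cor}

Part (1) is the finiteness conjecture of \cite{ParkInv}, restated as \cite[Conj.~1.4]{Park}; it was known for nice knots.
The leading term in (2) was conjectured in \cite{OSSS}, and proved there for braid-homogeneous knots and for fibered knots with at most $12$ crossings.

The fibers need not be Seifert surfaces.

\begin{mainthm}\label{thm:B}
Let $L$ be a link and let $\pi$ be any fibration of its exterior over the circle.
Then
\[
Z_L=\pm q^{r}\,x^{-\eu/2}\,\Phi_{L,\pi}\qquad\text{for some }r\in\tfrac12\mathbb{Z}.
\]
\end{mainthm}

Thus the counts in the different fibered cones of a link are, up to monomials, expansions of a single sequence of rational functions.
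This also proves the conjecture in \cite[Appendix~A]{Park}: the count in a fibered cone agrees with the corresponding series of \cite{PS}, up to a signed monomial, whenever that series is defined.

Both theorems are deduced from a formula for closed braids in arbitrary open books.
It involves an explicit operator $T_B$, defined in \eqref{eq:T}, which takes a signed sum over the ways of setting the variables of $B$ equal to $q^{\pm1}$.

\begin{mainthm}\label{thm:C}
Consider an open book of $S^3$ with binding $B$, page $\Sigma$ and Hopf invariant $\lambda$.
Let $L$ be a closed braid in it such that $\Delta_L\neq0$ and $\lk(L,B_j)>0$ for each component $B_j$ of $B$.
Let $\pi$ be the fibration of the exterior of $L\cup B$ by punctured pages, and let $\eu$ be its Euler class.
Then
\[
Z_L=(-1)^{|L|+|B|}(-q)^{-\lambda}\,q^{\frac12\left(b_1(\Sigma)-\Lambda(B)-\Lambda(L)-\lk(\eu,L)\right)}\;T_B\bigl(x^{-\eu/2}\Phi_{L\cup B,\pi}\bigr).
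\]
\end{mainthm}

When $B$ is the unknot and $L$ is a knot, this is Ito's formula \cite{Ito} in the form of \cite[Thm.~4.5]{Park}.
The main new ingredient is geometric.
Two open books related by a Hopf plumbing or by a Markov move, \emph{of either sign}, can be positioned so that one flow is transverse to the pages of both (Proposition~\ref{prop:move}).
The two expressions in Theorem~\ref{thm:C} are then obtained from one orbit count, by filling in the two bindings in different orders.
The Giroux--Goodman theorem \cite{GG} and the Markov theorem for open books \cite{Sko,Sun} reduce everything to the unknotted binding.

Several ideas are borrowed.
L\'opez Neumann and van der Veen \cite{LV} used the Giroux--Goodman theorem to find the top coefficient of the ADO invariants of a fibered link.
That the count depends only on the flow is observed in \cite[Appendix~A]{Park}.
The view of Hopf plumbing as a branched cover of a Markov move goes back to Montesinos and Morton \cite{MM91}.
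From \cite{Park} we use the invariance of $\Phi$ and its state sum on knot holders, but not the theorem on homogeneous braids.

\subsection*{Organization of the paper}
Section~\ref{sec:count} recalls the flow loop count and establishes three general properties of it.
Section~\ref{sec:braids} treats ordinary closed braids; this is the only place where quantum groups appear.
Section~\ref{sec:moves} constructs the common flows.
The three theorems and Corollary~\ref{cor} are proved in Section~\ref{sec:proofs}.

\subsection*{Future directions}
\begin{itemize}
\item Our proof does not produce a convergent inverted state sum. The conjecture of \cite{OSSS} that every fibered knot has a nice diagram is not addressed here.
\item Proposition~\ref{prop:move} does not involve $q$. One may hope to use it at other roots of unity, in order to compare $\Phi$ with the ADO invariants.
\end{itemize}

\section{Flow loop counts in link exteriors}\label{sec:count}

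In this section we compare the counts of different fibrations, show that the count is rational at each order in $\hbar$, and compute the effect of filling in a closed orbit.

\subsection{General setup}

Links are nonempty, oriented, and contained in $S^3$.
The exterior of $L$ is denoted by $Y_L$.
For a $1$-cycle $\gamma$ in $Y_L$ we write $x^\gamma=\prod_ix_i^{\lk(\gamma,L_i)}$, so that monomials are elements of $H_1(Y_L)$.
The symbol $\doteq$ means equality up to a signed monomial.

If $C$ is a knot in $Y_L$ with variable $y$, the Torres formula \cite{Tor} says that $\Delta_{L\cup C}|_{y=1}\doteq(x^C-1)\Delta_L$, where the right side is to be divided by $x-1$ if $L$ is a knot.
Iterating, for a link $C$ with variables $y=(y_j)$ we get
\begin{equation}\label{eq:torres}
\Delta_{L\cup C}|_{y=1}\neq0\qquad\text{if }\Delta_L\neq0\text{ and each }C_j\text{ is nonzero in }H_1(Y_L).
\end{equation}

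A \emph{fibration} of $Y_L$ is a submersion $\pi:Y_L\to S^1$ with connected fibers whose restriction to $\partial Y_L$ is also a submersion.
It defines a degree $\deg:H_1(Y_L)\to\mathbb{Z}$.
Choose a generic vector field $X$ with $d\pi(X)>0$, and a generic vector field $v$ tangent to the fibers, both pointing out of $Y_L$ along the boundary.
This is the condition of \cite{Park} that the link be a sink, with a collar removed.
The zero locus of $v$, oriented by $\pi$ and weighted by the index, is a $1$-cycle $\ell$.
Its class $\eu\in H_1(Y_L)$ is the relative Euler class.
By the Poincar\'e--Hopf theorem,
\begin{equation}\label{eq:PH}
\deg\eu=\chi(\text{fiber}).
\end{equation}

A link $\gamma\subset Y_L\setminus\ell$ positively transverse to the fibers has a \emph{self-linking number}
\[
\slk(\gamma)=\lk(\gamma,\gamma^v)-\lk(\gamma,\ell),
\]
where $\gamma^v$ is the push-off along $v$.
When $\gamma$ crosses $\ell$ the two terms jump by the same amount, so $\slk$ is defined for all positively transverse links.

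A closed orbit of $X$ with linearized return map $\phi$ is \emph{positive hyperbolic} if $\det(I-\phi)<0$, \emph{negative hyperbolic} if $\det(I+\phi)<0$, and \emph{elliptic} otherwise.
A \emph{multi-loop} is a finite, possibly empty, set of primitive closed orbits with positive multiplicities, in which elliptic orbits have multiplicity one.
As in \cite[\S3.3]{Park}, a hyperbolic orbit of multiplicity $d$ is drawn as $d$ parallel strands in a narrow band of its unstable manifold.
The sign $\sgn(\gamma)$ of a multi-loop is $-1$ raised to the total multiplicity of its elliptic and negative hyperbolic orbits.

\begin{defn}
The \emph{flow loop count} and its normalization are
\[
\Phi_{L,\pi}=\sum_{\text{multi-loops }\gamma}\sgn(\gamma)\,q^{\slk(\gamma)}x^\gamma,
\qquad
\tPhi_{L,\pi}=x^{-\eu/2}\,\Phi_{L,\pi}.
\]
\end{defn}

\begin{thm}[{\cite[\S2.4 and Appendix~A]{Park}}]\label{thm:Park}
There are finitely many multi-loops of each degree.
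The series $\Phi_{L,\pi}$ is independent of $X$ and $v$, and depends only on the isotopy class of $(L,\pi)$.
\end{thm}

We omit $\pi$ when it is understood.
As formal sums over $\frac12H_1(Y_L)$, neither $\Phi$ nor $\tPhi$ depends on the orientation of $L$.

Let $\mathcal N_\pi$ be the ring of sums $\sum c_hx^h$, with $h\in\frac12H_1(Y_L)$ and $c_h\in\mathbb{Q}$, having finitely many terms below each degree.
Putting $q=e^\hbar$, we regard $\tPhi_{L,\pi}$ as an element of $\mathcal N_\pi[[\hbar]]$.
The ring $\mathcal N_\pi$ is a domain, and its fraction field contains the rational functions in the $x_i^{1/2}$.
Series and rational functions are compared in that field.

\subsection{Compatible fibrations}

Two fibrations $\pi,\pi'$ of $Y_L$ are \emph{compatible} if, for every $s\in[0,1]$, the form $(1-s)\,d\pi+s\,d\pi'$ and its restriction to $\partial Y_L$ are nowhere zero.
The next lemma is the argument of \cite[Appendix~A]{Park}.

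\begin{lem}\label{lem:compatible}
Compatible fibrations have the same Euler class and the same flow loop count.
\end{lem}

\begin{proof}
At each point there is a vector on which both $d\pi$ and $d\pi'$ are positive, and at a boundary point it can be chosen tangent to the boundary.
A partition of unity gives a vector field with these properties.
Add a small multiple of a field $\mathbf n$ that points outward along the boundary, and perturb generically.
The resulting field $X$ serves for both fibrations.

Projection along $X$ identifies both $\ker d\pi$ and $\ker d\pi'$ with the oriented bundle $TY_L/\mathbb{R}X$.
Since $X$ is nearly tangent to the boundary, a generic section of this bundle that equals $\mathbf n$ on the boundary gives an outward-pointing $v$ for both fibrations.
With these choices the cycles $\ell$ coincide, and the two sums agree term by term.
\end{proof}

\subsection{Rationality}

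We write $[n]_q=(1-q^n)/(1-q)$, and form $q$-factorials and $q$-multinomial coefficients from these.
The following lemma uses Rozansky's device \cite{Roz} of differentiating with respect to auxiliary parameters, as in \cite[\S5]{Park}.

\begin{lem}\label{lem:rational}
Let $|L|\geq2$ and let $\pi$ be a fibration of $Y_L$.
Then $\Delta_L\neq0$, and every $\hbar$-coefficient of $\Phi_{L,\pi}$ is a Laurent polynomial divided by a power of $\Delta_L$.
\end{lem}

\begin{proof}
Cut the fiber into a single disk along a system of arcs.
By \cite[Cor.~3.6]{Park}, there is a flow with one elliptic orbit $\gamma_0$, of degree one, whose other closed orbits are those of a knot holder swept out by the arcs.
Let $\Gamma$ be the directed graph whose vertices are the arcs and whose edges are the strips running from one arc to another in one turn.
A \emph{state} $\sigma$ assigns a number $\sigma_E\in\mathbb{Z}_{\geq0}$ to each edge, with equal inflow and outflow at each vertex.
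The state sum of \cite[\S3.4]{Park} has the form
\begin{equation}\label{eq:statesum}
\Phi_{L,\pi}=\sum_{j=0}^1(-x^{\gamma_0})^j\sum_\sigma q^{Q_j(\sigma)}
\prod_{\text{vertices }p}\frac{[\sum_{E\to p}\sigma_E]_q!}{\prod_{E\to p}[\sigma_E]_q!}\;\prod_Ew_E^{\sigma_E},
\end{equation}
where the $w_E$ are signed monomials in $x$ and the $Q_j$ are polynomials of degree at most two.
Its derivation applies to any link exterior, since it only counts crossings in a fixed planar projection.
The ways of interleaving the strands that arrive at an arc give the $q$-multinomials.
Crossings and twists of strips give quadratic terms of $Q_j$, and crossings with $\gamma_0$ and $\ell$ give terms of degree at most one.

The quotient $[n]_q!/n!$ is a power series in $\hbar$ whose coefficients are polynomials in $n$, because this is true of its logarithm
$\sum_{i=1}^n\log\frac{e^{i\hbar}-1}{i(e^\hbar-1)}$.
Treat the $w_E$ as independent variables, and let $\mathcal W$ be the adjacency matrix of $\Gamma$ with these weights.
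At $q=1$ the sum over $\sigma$ equals $1/\det(I-\mathcal W)$, by MacMahon's master theorem.
Each $\hbar$-coefficient of the sum over $\sigma$ is therefore obtained from $1/\det(I-\mathcal W)$ by applying a polynomial in the operators $w_E\,\partial/\partial w_E$.
Its denominator is a power of $\det(I-\mathcal W)$.

Now restore the values of the $w_E$.
The determinant is then $1$ plus terms of positive degree.
The fiber retracts onto the wedge of circles dual to the arcs, which presents $\pi_1(Y_L)$ as a mapping torus group with stable letter $\gamma_0$.
Up to units, transposition and $x\mapsto x^{-1}$, the matrix $I-\mathcal W$ is the Fox matrix of this presentation with the column of $\gamma_0$ deleted.
Hence
\[
\det(I-\mathcal W)\doteq(1-x^{\gamma_0})\,\Delta_L,
\]
and in particular $\Delta_L\neq0$.

Finally, $\gamma_0$ is the suspension of a base point that the monodromy has been isotoped to fix.
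Dragging this point around a loop in the fiber changes the class of $\gamma_0$ by an arbitrary element of $\ker(\deg)$, which is nonzero because $|L|\geq2$.
Distinct classes of degree one give coprime polynomials $1-x^{\gamma_0}$.
Since $\Phi_{L,\pi}$ does not depend on the choice, its reduced denominators divide powers of $\Delta_L$.
\end{proof}

An identity $\Delta_L^N\,G=P$ with $P$ a Laurent polynomial does not refer to a completion.
So compatible fibrations also give the same rational functions.

\subsection{Filling in closed orbits}

Consider a link $L\cup C$, with variables $x$ for $L$ and $y$ for $C$.
Define
\begin{equation}\label{eq:T}
T_CG=\sum_{\epsilon\in\{\pm1\}^{|C|}}\Bigl(\prod_j\epsilon_j\,x^{\epsilon_jC_j/2}\Bigr)\,q^{\frac12\sum_{i<j}\epsilon_i\epsilon_j\lk(C_i,C_j)}\;G\big|_{y_j=q^{\epsilon_j}}.
\end{equation}
For a knot $C$ this is $x^{C/2}G(x,q)-x^{-C/2}G(x,q^{-1})$.

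The operator $T_C$ makes sense on $\mathcal N_\pi[[\hbar]]$ if the meridians of $C$ have degree zero.
It also makes sense on series whose coefficients are rational functions with denominators that are not identically zero at $y=1$.
When both descriptions apply they agree, as one sees modulo each power of $\hbar$ by clearing denominators.
Directly from the definition,
\begin{equation}\label{eq:Tprops}
T_{C\cup C'}=T_CT_{C'}=T_{C'}T_C,\qquad T_{-C}=(-1)^{|C|}T_C,
\end{equation}
where $-C$ is $C$ with all orientations reversed.

The next lemma generalizes a computation made for the braid axis in \cite[\S5]{Park}.

\begin{lem}\label{lem:filling}
Let $\pi$ be a fibration of $Y_L$, let $\eta=\pm1$, and let $C\subset Y_L$ be a link along which $\eta\,d\pi>0$.
Let $\eu$ be the Euler class of the restriction of $\pi$ to $Y_{L\cup C}$.
Then the Euler class of $\pi$ on $Y_L$ is $\eu+\eta[C]$, and
\[
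\tPhi_L=(-\eta)^{|C|}\,q^{-\frac12(\eta\lk(\eu,C)+\Lambda(C))}\;T_C\tPhi_{L\cup C}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:Tprops} we may assume $\eta=1$.
Suppose first that $C$ is a knot.
Choose $X$ and $v$ on $Y_{L\cup C}$, and let $\ell$ be the zero locus of $v$.
Both fields point into the tube around $C$.
Extend them so that $C$ is an attracting orbit and is the only closed orbit in the tube, and so that $v$ has a single zero in each meridian disk, a radial sink on $C$.
The new zero locus is $\ell+C$, which gives the Euler class.

The orbit $C$ is elliptic.
So the multi-loops in $Y_L$ are $\gamma$ and $\gamma\cup C$, where $\gamma$ is a multi-loop in $Y_{L\cup C}$.
Filling in $C$ lowers $\slk(\gamma)$ by $\lk(\gamma,C)$.
A parallel copy $C'$ of $C$ satisfies $\lk(C',C'^{\,v})=\lk(C',C)$, so $\slk(C)=-c$, where $c=\lk(\eu,C)$.
Since $\slk(\gamma\cup C)=\slk(\gamma)+2\lk(\gamma,C)+\slk(C)$ in $Y_L$, we obtain
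\[
\Phi_L(x)=\Phi_{L\cup C}(x,q^{-1})-q^{-c}x^C\,\Phi_{L\cup C}(x,q).
\]
Substituting $\Phi_{L\cup C}=x^{\ell/2}y^{c/2}\tPhi_{L\cup C}$ gives $\tPhi_L=-q^{-c/2}T_C\tPhi_{L\cup C}$.

In general, fill in $C_1,C_2,\dots$ in turn.
At the $j$th step $c=\lk(\eu+C_1+\dots+C_{j-1},C_j)$, and these numbers add up to $\lk(\eu,C)+\Lambda(C)$.
\end{proof}

\section{Closed braids and Verma modules}\label{sec:braids}

In this section we prove Theorem~\ref{thm:C} for the open book with unknotted binding.

\subsection{The MMR expansion of a link}\label{subsec:MMR}

We use $U_q(\mathfrak{sl}_2)$ with $[H,F]=-2F$ and $\Delta(F)=F\otimes1+q^{-H/2}\otimes F$.
Its universal $R$-matrix has the form $R=q^{H\otimes H/4}\bigl(1+\sum_{r\geq1}c_rE^r\otimes F^r\bigr)$.
A positive crossing acts by $\check R$, which is $R$ followed by the flip.
The Verma module $V_\nu$ has highest weight $\nu$ and basis $F^rv_0$, graded by $|F^rv_0|=r$.
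We write $\mathsf d$ for the total grading operator on a tensor product.

Let $L$ be the closure of a braid $\beta$ whose first strand lies on $L_1$, and let $w_i$ be the self-writhe of $L_i$.
Color the strands of $L_i$ by $V_{n_i-1}$, with $n_i$ generic, and put $x_i=q^{-n_i}$.
Let $\langle v_0|\beta|v_0\rangle$ be the matrix element of $\beta$ at the highest weight vector of the first factor.
It is an operator on the tensor product $W'$ of the remaining factors.
Set
\begin{equation}\label{eq:S}
\begin{split}
S_\beta(\xi)={}&(-1)^{|L|}\,(x_1^{-\frac12}-x_1^{\frac12})\,
q^{-\frac14\sum_iw_i(n_i^2-1)-\frac12\sum_{i<j}\lk(L_i,L_j)n_in_j}\\
&\times\Tr_{W'}\bigl(\xi^{\mathsf d}\,q^{H/2}\,\langle v_0|\beta|v_0\rangle\bigr).
\end{split}
\end{equation}
This is a power series in $\xi$ whose coefficients are Laurent polynomials in $q^{1/2}$ and the $x_i^{1/2}$.

\begin{thm}[Rozansky \cite{Roz,RozLinks}]\label{thm:Roz}
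Each $\hbar$-coefficient of $S_\beta(\xi)$ is a rational function whose denominator is a power of a polynomial $D_\beta(x,\xi)$.
One has $D_\beta(x,1)\doteq(1-x_1)\Delta_L$ if $|L|\geq2$, and $D_\beta(x,1)\doteq\Delta_L$ for a knot.
If $\Delta_L\neq0$, then the series
\[
Z_L:=S_\beta(1)
\]
is an invariant of the oriented link $L$; it depends neither on $\beta$ nor on the component that is left open.
For a knot, $Z_K=(x^{1/2}-x^{-1/2})\MMR_K$.
\end{thm}

Up to elementary normalization factors, $Z_L$ is Rozansky's $U(1)$-reducible connection contribution.
It is the series that the inverted state sums of \cite{ParkInv,PS} resum.
The following property is also essentially due to Rozansky; we include the argument to fix the normalization.

\begin{lem}\label{lem:remove}
If $\Delta_L\neq0$ and $C$ is a knot that is nonzero in $H_1(Y_L)$, then $T_CZ_{L\cup C}=Z_L$.
\end{lem}

\begin{proof}
Present $L\cup C$ by a braid whose first strand lies on $L$, with $k$ strands on $C$.
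The module $V_0$ contains $V_{-2}$, with grading shifted by one, and the quotient is the trivial module.
This filters the tensor product.
The braid permutes the strands of $C$ cyclically, so a graded piece contributes to the trace only if it has the same module on all these strands.
Hence the trace in \eqref{eq:S} for $n_C=1$, minus $\xi^k$ times the trace for $n_C=-1$, is the trace for the braid with $C$ deleted.

By \eqref{eq:torres}, the denominators do not vanish identically when $\xi$ and the variable $y$ of $C$ both equal $1$.
So we may put $\xi=1$ in this identity.
Restoring the prefactors in \eqref{eq:S} gives
\[
Z_L=-\sum_{\epsilon=\pm1}\epsilon\,x^{-\epsilon C/2}\,Z_{L\cup C}\big|_{y=q^{-\epsilon}}=T_CZ_{L\cup C}.\qedhere
\]
\end{proof}

\subsection{A closed braid together with its axis}

Let $\beta$ be any braid, with $k$ strands and writhe $w$.
Let $L$ be its closure and let $A$ be its axis, with variable $z$.
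The exterior of $L\cup A$ is fibered by punctured disks, and a knot holder for this fibration is given in \cite[\S4.1]{Park}.\footnote{The outer boundary of the disk is a source there. To make it a sink, attach a collar containing a repelling invariant torus with irrational rotation, and turn $v$ through a half turn across the collar. This creates no closed orbits and no zeros of $v$.}

A state on this knot holder records the number of flow lines in each of the $k-1$ gaps between adjacent strands, at each height.
At a crossing $\sigma_i^{\pm1}$, the $a$ lines in gap $i$ are joined by $b$ lines from gap $i-1$ and $c$ lines from gap $i+1$.
Here $b=0$ if $i=1$, and $c=0$ if $i=k-1$.
By \cite[Prop.~4.1]{Park} and its mirror image, the weight of the crossing is
\[
(-1)^a\,q^{\pm\frac12(a^2+a+b+c)}\qbin{a+b+c}{a,b,c}_{q^{\pm1}}
\]
times a monomial that records linking with $L$.

We compute that linking from the places where flow lines pass over $L$.
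They pass over the understrand of the crossing only: $a+b$ of them do so at a positive crossing, and $a+c$ at a negative one.
We may also multiply each weight by $q^{(b-c)/2}$, since the net horizontal displacement $\sum(b-c)$ of a closed state is zero.
Writing $x_u$ and $x_o$ for the variables of the understrand and the overstrand, we arrive at the weights
\begin{equation}\label{eq:weights}
\begin{aligned}
\omega^+&=(-1)^aq^{\binom a2}\qbin{a+b+c}{a,b,c}_q(qx_u)^{a+b},\\
\omega^-&=(-1)^aq^{-\binom a2}\qbin{a+b+c}{a,b,c}_{q^{-1}}(qx_u)^{-a-c}.
\end{aligned}
\end{equation}
Thus $\Phi_{L\cup A}=\sum z^m\prod\omega^\pm$, summed over closed states, where $m$ is the total number of lines.

The second step of the next proof is a multivariable form of Kohno's theorem \cite{Koh}; see also \cite{Mar} and \cite[Thm.~4.4]{Park}.

\begin{prop}\label{prop:axis}
The fibration by punctured disks satisfies $\lk(\eu,L)=-w$ and
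\[
Z_{L\cup A}=(-1)^{|L|+1}\,q^{\frac12(w-\Lambda(L))}\,\tPhi_{L\cup A}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1: The Euler class.}
On a disk with punctures $p_1,\dots,p_k$, put $P(\zeta)=\prod_j(\zeta-p_j)$.
Up to a generic perturbation, take $v=-\overline{P'/P}$, turned outward in a collar of the outer boundary.
Its zeros are the $k-1$ roots of $P'$, counted negatively, so $\lk(\eu,A)=1-k$.
Likewise $-\lk(\eu,L_i)$ is the winding number of
\[
\prod_{p_j\in L_i}P'(p_j)=\prod_{p_j\in L_i}\;\prod_{l\neq j}(p_j-p_l).
\]
A crossing contributes $\pm\frac12$ to this number for each of its strands that lies on $L_i$.
Hence $\lk(\eu,L)=-w$, and
\begin{equation}\label{eq:euleraxis}
\tPhi_{L\cup A}=z^{\frac{k-1}2}\,\Pi\cdot\Phi_{L\cup A},\qquad \Pi=\prod_{\text{crossings}}(x_ox_u)^{\pm\frac14}.
\end{equation}

\textbf{Step 2: The trace on Verma modules.}
Let $W$ be the tensor product of the $k$ Verma modules coloring $\beta$.
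Define
\[
f_j=(q^{-H/2})^{\otimes(j-1)}\otimes F\otimes1^{\otimes(k-j)},\qquad G_j=f_1+\dots+f_j,\qquad G_0=0.
\]
Then $f_jG_{j-1}=qG_{j-1}f_j$.
The operator $G_j$ is the action of $F$ on the first $j$ factors, so it commutes with $\check R_i$ for $j\neq i$.
The vectors $G_k^{a_k}\cdots G_1^{a_1}v_0^{\otimes k}$ form a basis of $W$, because their lexicographically leading terms are $f_k^{a_k}\cdots f_1^{a_1}v_0^{\otimes k}$.

Put $e_q(t)=\sum_rt^r/[r]_q!$, so that $e_q(t)^{-1}=\sum_r(-1)^rq^{\binom r2}t^r/[r]_q!$.
The $q$-binomial theorem gives
\begin{equation}\label{eq:qexp}
e_q(tG_j)=e_q(tG_{j-1})\,e_q(tf_j),\qquad e_{q^{-1}}(tG_j)=e_{q^{-1}}(tf_j)\,e_{q^{-1}}(tG_{j-1}).
\end{equation}
Let $\psi=G_{i-1}^{a_{i-1}}\cdots G_1^{a_1}v_0^{\otimes k}$.
Suppose that $\check R_i$ maps $V_\nu\otimes V_{\nu'}$ to $V_{\nu'}\otimes V_\nu$, and put $y=q^{-\nu}$.
Since $Ev_0=0$,
\[
\check R_i\,f_{i+1}^r\psi=q^{\nu\nu'/4}\,y^rf_i^r\psi .
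\]
Apply $\check R_i$ to $e_q(tG_i)\psi=e_q(tG_{i+1})\,e_q(tf_{i+1})^{-1}\psi$, and apply $\check R_i^{-1}$ to $e_{q^{-1}}(tG_i)\psi=e_{q^{-1}}(tf_i)\,e_{q^{-1}}(tG_{i-1})\psi$.
Using \eqref{eq:qexp} again, we get
\begin{align*}
\check R_i\;e_q(tG_i)\psi&=q^{\nu\nu'/4}\;e_q(tG_{i+1})\,e_q(ytG_i)^{-1}\,e_q(ytG_{i-1})\,\psi,\\
\check R_i^{-1}e_{q^{-1}}(tG_i)\psi&=q^{-\nu\nu'/4}\;e_{q^{-1}}(y^{-1}tG_{i+1})\,e_{q^{-1}}(y^{-1}tG_i)^{-1}\,e_{q^{-1}}(tG_{i-1})\,\psi.
\end{align*}
So the coefficient of $G_{i+1}^cG_i^aG_{i-1}^b\psi$ in $\check R_i^{\pm1}G_i^{a+b+c}\psi$ is $q^{\pm\nu\nu'/4}\omega^\pm$, with $y$ in place of $qx_u$.
This is the transpose of \eqref{eq:weights}.
For both signs, after input and output are exchanged, the strand colored $V_\nu$ is the understrand, so indeed $y=qx_u$.

Transposition reverses the braid word.
This does not change the graded trace on $W$, because $\check R$ is self-adjoint for the product of the Shapovalov forms, which are nondegenerate for generic weights.
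The exponent $a_k$ never decreases, so it is constant along every term of the trace, and summing over it gives $1/(1-z)$.
Finally, a crossing between $L_i$ and $L_j$ has $q^{\nu\nu'/4}=q^{n_in_j/4}(qx_ix_j)^{1/4}$.
Therefore
\begin{equation}\label{eq:trace}
\Tr_W(z^{\mathsf d}\beta)=q^{\frac14\sum_iw_in_i^2+\frac12\sum_{i<j}\lk(L_i,L_j)n_in_j}\;q^{\frac w4}\,\Pi\cdot\frac{\Phi_{L\cup A}(x,z)}{1-z}.
\end{equation}

\textbf{Step 3: Opening the axis.}
The link $L\cup A$ is the closure of the braid $\beta'$ obtained from $\beta$ by adding a first strand that encircles all the others once positively.
Color this strand by $V_{n_0-1}$, with $z=q^{-n_0}$.
The encircling acts on $V_{n_0-1}\otimes W$ by $R_{21}R$, and $\langle v_0|R_{21}R|v_0\rangle=q^{(n_0-1)H/2}$.
Together with the factor $q^{H/2}$ in \eqref{eq:S}, this inserts into the trace over $W$ the operator
\[
q^{n_0H/2}=q^{\frac12\sum_i\lk(A,L_i)n_0n_i}\,z^{\frac k2+\mathsf d}.
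\]
By \eqref{eq:trace} and the identity $\sum_iw_i=w-2\Lambda(L)$,
\[
S_{\beta'}(\xi)=(-1)^{|L|+1}\,(z^{-\frac12}-z^{\frac12})\,q^{\frac12(w-\Lambda(L))}\,z^{\frac k2}\,\Pi\cdot\frac{\Phi_{L\cup A}(x,\xi z)}{1-\xi z}.
\]
Put $\xi=1$ and use \eqref{eq:euleraxis}.
\end{proof}

\begin{cor}\label{cor:axis}
Theorem~\ref{thm:C} holds when $B$ is the unknot. That is, if $\Delta_L\neq0$, then
\[
Z_L=(-1)^{|L|+1}\,q^{\frac12(w-\Lambda(L))}\;T_A\tPhi_{L\cup A}.
\]
\end{cor}

\begin{proof}
Apply $T_A$ to Proposition~\ref{prop:axis}, and use Lemma~\ref{lem:remove}.
\end{proof}

\begin{rmk}
Corollary~\ref{cor:axis} is the only result of this section needed for Theorems~\ref{thm:A} and~\ref{thm:C}.
For a knot it coincides with Ito's formula, as stated in \cite[Thm.~4.5]{Park}.
So the results for knots do not depend on the link case of Theorem~\ref{thm:Roz}.
\end{rmk}

\section{Stabilizations carried by a common flow}\label{sec:moves}

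This section is purely topological.
We write down one formula that performs both Markov moves and Hopf plumbings, and check that the old and new fibrations are compatible.

\subsection{Open books}

We describe an open book by a smooth map $f:S^3\to\mathbb{C}$ such that $0$ is a regular value and $\arg f$ is a submersion away from the binding $B=f^{-1}(0)$.
The binding is oriented so that $\arg f$ increases along its positive meridians.
Multiplying $f$ by a positive function or by a constant phase changes neither $B$ nor $d\arg f$, and we do so freely.
A \emph{closed braid} is a link $L\subset S^3\setminus B$ along which $d\arg f>0$.

We need two kinds of embedded arcs in a page, both transverse to its boundary.
\begin{itemize}
\item A \emph{Markov arc} runs from $B$ to a point of $L$, and is otherwise disjoint from $B\cup L$.
The two \emph{Markov stabilizations} along it drag $L$ along the arc and give it one extra turn around $B$.
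They differ in the direction in which the extra turn advances along $B$.
\item A \emph{plumbing arc} is properly embedded and disjoint from $L$.
Plumbing a positive or negative Hopf band onto the page along it gives the page of a new open book \cite{Sta}.
\end{itemize}

We use the following three results.

\begin{thm}[{Giroux--Goodman \cite[Thm.~1]{GG}}]\label{thm:GG}
Any two open books of $S^3$ become isotopic after finitely many positive and negative Hopf plumbings on each.
\end{thm}

\begin{thm}[Skora \cite{Sko}, Sundheim \cite{Sun}]\label{thm:Markov}
Two closed braids in the same open book that are isotopic as oriented links are related by isotopies through closed braids, Markov stabilizations, and their inverses.
\end{thm}

\begin{thm}[Rudolph \cite{Rud}, Neumann--Rudolph \cite{NR}]\label{thm:lambda}
The Hopf invariant $\lambda$ of an open book of $S^3$ is an integer isotopy invariant.
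It vanishes for the unknot, is unchanged by positive Hopf plumbing, and increases by one under negative Hopf plumbing.
\end{thm}

\subsection{A local model}

Let $\arc$ be a Markov arc or a plumbing arc, which we may assume to lie in the page $\arg f=0$.
Put $\kappa=1$ in the first case and $\kappa=2$ in the second.

\begin{lem}\label{lem:model}
Let $\eta=\pm1$.
After multiplying $f$ by a positive function, there are coordinates $(\zeta,t)\in\mathbb{C}\times\mathbb{R}$ of orientation $\eta$, on an arbitrarily small neighborhood of $\arc$, with the following properties.
In these coordinates
\[
f=e^{it}u,\qquad u=1-\zeta^\kappa,\qquad\arc=\{t=0,\ 0\leq u\leq1\}.
\]
The chart contains a box $Q=\{|u|\leq10,\ |t|\leq2\tau\}$ with $0<\tau<1$.
It meets $L$ in the line $\zeta=0$ if $\kappa=1$, and misses $L$ if $\kappa=2$.
\end{lem}

\begin{proof}
The displayed formulas describe an arc of the same kind in a local open book, which we call the model.
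Near $\arc$, choose a function $\nu$ that vanishes on $\arc$ and on $L$, and restricts to a submersion on the page.
Choose also a function $r$, smooth off $B$, that maps $\arc$ diffeomorphically onto $[0,1]$ and equals $|f|$ near the initial point.
Near the final point we require $r=1$ along $L$ if $\kappa=1$, and $r=1-|f|$ if $\kappa=2$.

Then $(r,\arg f,\nu)$ is a chart along $\arc\setminus B$, and $(f,\nu)$ is a chart at each point of $\arc\cap B$.
Make the same choices in the model.
Matching these charts gives a diffeomorphism between neighborhoods of the two arcs.
It preserves $\arg f$ and $L$, and it preserves $f$ near $B$.
So it preserves $f$ up to a smooth positive factor, which we absorb into $f$.
Replacing $\nu$ by $-\nu$ reverses its orientation, so both signs $\eta$ occur.

It remains to enlarge the range of $u$.
The map $(f,t)$ is a $\kappa$-fold cover of $\Omega\times[-3\tau,3\tau]$, for some smooth closed convex neighborhood $\Omega$ of $[0,1]$ and all small $\tau$.
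If $\kappa=2$, it is branched over the curve $(e^{it},t)$.
Choose a diffeomorphism from $\Omega$ onto the disk of radius $11$ that preserves arguments and is the identity near $[0,1]$.
Take $\tau$ so small that it is the identity near $e^{it}$ for $|t|\leq3\tau$.
Composing $f$ with this diffeomorphism multiplies $f$ by a positive function, which we extend over $S^3$.
For the new $f$, put $u=e^{-it}f$, and let $\zeta$ be the $\kappa$th root of $1-u$ that agrees with the old coordinate near $\arc$.
\end{proof}

\subsection{The common flow}

\begin{prop}\label{prop:move}
Let $L$ be a closed braid for $f$, let $\arc$ be a Markov arc or a plumbing arc, and let $\eta=\pm1$.
There is an open book $f'$, with binding $B'$ disjoint from $B\cup L$, such that:
\begin{enumerate}
\item $L$ is a closed braid for $f'$;
\item $\eta\,d\arg f>0$ along $B'$, and $\eta\,d\arg f'>0$ along $B$;
\item $\arg f$ and $\arg f'$ are compatible fibrations of the exterior of $L\cup B\cup B'$;
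\item for a Markov arc, the pair $(f',L)$ is isotopic to $(f,L^+)$, where $L^+$ is a Markov stabilization along $\arc$, and the two values of $\eta$ give the two stabilizations;
\item for a plumbing arc, the page of $f'$ is obtained from that of $f$ by plumbing a Hopf band of sign $\eta$ along $\arc$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: Construction.}
Take the coordinates of Lemma~\ref{lem:model}.
In them $\eta\,dt>0$ along $B$.
Extend $t$, modulo $2\pi$, to a neighborhood $U$ of $B\cup Q$ so that $\eta\,dt>0$ along all of $B$, and put $u=e^{-it}f$ on $U$.
If $U$ is small, then $(u,t)$ is a local coordinate system on $U$ away from the line $\zeta=0$, and $L\cap U$ is contained in that line.

Fix a smooth $\rho:S^3\to[0,1]$ that is supported in $U$, equals $1$ near $B$, and equals $\rho_0(|u|)$ near $Q$.
Here $\rho_0=1$ on $[0,4]$, $\rho_0=0$ on $[9,\infty)$, and $|\rho_0'|\leq\frac13$.

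Let $\varepsilon>0$ be small.
Let $\delta(t)$ be a smooth path that equals $-\varepsilon$ for $t\notin[\tau/2,\tau]$ and in between runs once counterclockwise, without reversing, around the circle with diameter $[-\varepsilon,2]$.
This circle encloses $0$ and $1$, so
\begin{equation}\label{eq:delta}
|\delta|\leq2,\qquad\frac{d}{dt}\arg\delta\geq0,\qquad\frac d{dt}\arg(1-\delta)\geq0.
\end{equation}
Regard $\delta$ as a function on $Q$, and set $\delta=-\varepsilon$ outside $Q$.
Then $\rho\delta$ is smooth, and we define
\[
f'=f-\rho\,\delta\,e^{it}.
\]
On $U$ this is $e^{it}(u-\rho\delta)$.

\textbf{Step 2: Compatibility.}
Put $\alpha_s=(1-s)\,d\arg f+s\,d\arg f'$.
We cover $S^3$ by three regions.

The first is the interior of $\{\rho=1\}$.
There the zeros of $f'$ form the curve $B'=\{u=\delta\}$.
They are regular and lie off $B\cup L$, since $\delta\neq0,1$.
We have
\begin{equation}\label{eq:alpha}
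\alpha_s=dt+(1-s)\,d\arg u+s\,d\arg(u-\delta).
\end{equation}
Off the line $\zeta=0$, the restriction of $\alpha_s$ to a level set of $t$ is the imaginary part of
\[
\frac{u-(1-s)\delta}{u\,(u-\delta)}\,du.
\]
It vanishes only where $u=(1-s)\delta$ with $0<s<1$.
At such a point, with $\partial_t$ taken at constant $u$,
\[
\alpha_s(\partial_t)=1+s\operatorname{Im}\frac{-\dot\delta}{u-\delta}=1+\frac d{dt}\arg\delta>0.
\]
Along the line $\zeta=0$, the form $\alpha_s$ restricts to $\bigl(1+s\frac d{dt}\arg(1-\delta)\bigr)dt$, a positive multiple of $dt$.
Moreover, both $d\arg f$ along $B'$ and $d\arg f'$ along $B$ equal $\bigl(1+\frac d{dt}\arg\delta\bigr)dt$.
Both bindings are oriented by $\eta\,dt$, which gives the inequalities in (2).

The second region is $Q\cap\{|u|\geq3\}$, which misses $L$.
On each circle where $|u|$ and $t$ are constant, $\rho\delta$ is a constant of modulus less than $|u|$.
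So $f'\neq0$, and both $\arg f$ and $\arg f'$ have positive derivative along the circle.

The third region is the closure of what remains.
It is compact, misses $B$, and does not depend on $\varepsilon$.
Near it, $f'=f+\varepsilon\rho e^{it}$ tends to $f$ in $C^1$ as $\varepsilon\to0$.
So for small $\varepsilon$ we have $f'\neq0$ and $\alpha_s\neq0$ there, and $\alpha_s>0$ along $L$.

Thus $f'$ is an open book, (1) and (2) hold, and $\alpha_s$ has no zeros.
It remains to restrict $\alpha_s$ to the boundaries of thin tubes.
Around $L$, every $\alpha_s$ is positive in the longitudinal direction.
Around $B$, use a tube on whose boundary $|f|$ is constant.
There $\alpha_0$ is nonzero on meridians.
For $s>0$, the form $\alpha_s$ restricts to $s\,d\arg f'$ on the level curves of $f$, and this is nonzero by (2).
The case of $B'$ is symmetric.
This proves (3).

\textbf{Step 3: Markov arcs.}
Since $|\rho_0'|\,|\delta|\leq\frac23$, for each $t$ the map
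\begin{equation}\label{eq:h}
u\longmapsto u-\rho_0(|u|)\,\delta(t)
\end{equation}
is a diffeomorphism of the disk $|u|\leq10$ that is the identity near the boundary.
Suppose $\kappa=1$.
Define $h:S^3\to S^3$ by $(u,t)\mapsto(u-\rho\delta,t)$ in the local coordinates on $U$, and by the identity elsewhere.
It is a diffeomorphism of $Q$, and it is $C^1$-close to the identity outside $Q$.
So $h$ is a diffeomorphism, and scaling $\delta$ down to zero gives an isotopy from $h$ to the identity.

We have $f'=f\circ h$, so $h$ carries $(f',L)$ to $(f,h(L))$.
Inside $Q$, it replaces the strand $u=1$ by the strand $u=1-\delta(t)$.
This strand makes one extra turn around $B=\{u=0\}$ while $t$ increases, that is, while advancing along $B$ in the direction given by $\eta$.
Outside $Q$, the link $h(L)$ is $C^1$-close to $L$.
This proves (4).

\textbf{Step 4: Plumbing arcs.}
Suppose $\kappa=2$.
Outside $Q$, the page $\arg f'=0$ is a small perturbation of the page $\arg f=0$.
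Inside $Q$, its slice at time $t$ is the preimage under $u=1-\zeta^2$ of an embedded arc from $\delta(t)$ to the boundary of the disk, namely the arc that \eqref{eq:h} sends to the radius of argument $-t$.
This arc passes through the branch value $u=1$ exactly when
\begin{equation}\label{eq:saddle}
t+\arg(1-\delta(t))\in2\pi\mathbb{Z}.
\end{equation}
At all other times the slice consists of two disjoint arcs, joining the two points of $B'$ to the boundary.
At a time satisfying \eqref{eq:saddle}, these arcs meet in a saddle at $\zeta=0$ and reconnect.

The two arcs cut the slice into a disk, so they can be straightened by an isotopy preserving $t$.
The page in $Q$ then becomes the standard Seifert surface of a two-strand braid: two sheets, joined by one half-twisted band for each solution of \eqref{eq:saddle}.
By \eqref{eq:delta}, the left side of \eqref{eq:saddle} has positive derivative.
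So all the bands are positive for the orientation $(\zeta,t)$, just as for the pages of $\zeta^2-e^{int}$ with $n>0$.

The same description applies to $f$, with $\delta=0$.
In that case \eqref{eq:saddle} has the single solution $t=0$, and the cocore of the corresponding band is $\arc$.
For $f'$, the left side of \eqref{eq:saddle} increases from $-2\tau$ to $2\pi+2\tau$, so there are two solutions.
Passing from $f$ to $f'$ therefore replaces the surface of $\sigma^\eta$ by the surface of $\sigma^{2\eta}$.
This is the plumbing of a Hopf band of sign $\eta$ along the cocore $\arc$ (see \cite{Sta}), which proves (5).
\end{proof}

\section{Quantum group invariants from open books}\label{sec:proofs}

\subsection{Independence of the open book}

Fix an oriented link type $L$ with $\Delta_L\neq0$.
Call $(f,L)$ \emph{admissible} if $L$ is a closed braid for $f$ and $\lk(L,B_j)>0$ for every component $B_j$ of the binding.
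When the binding is connected, every closed braid is admissible.
Let $I(f,L)$ be the right-hand side of the formula in Theorem~\ref{thm:C}:
\begin{equation}\label{eq:I}
I(f,L)=(-1)^{|L|+|B|}(-q)^{-\lambda}\,q^{\frac12\left(1-\chi-\Lambda(B)-\Lambda(L)-\lk(\eu_f,L)\right)}\;T_B\tPhi_{L\cup B,\arg f}.
\end{equation}
Here $\chi$ is the Euler characteristic of the page, and $\eu_f$ is the Euler class of $\arg f$ on $Y_{L\cup B}$.
The operator $T_B$ acts on rational functions, which is permitted by Lemma~\ref{lem:rational} and \eqref{eq:torres}.
By Theorem~\ref{thm:Park}, $I(f,L)$ is unchanged by isotopies of the pair $(f,L)$, and in particular by isotopies of $L$ through closed braids.

\begin{prop}\label{prop:invariance}
Let $f'$ be obtained from $f$ as in Proposition~\ref{prop:move}.
If $(f,L)$ and $(f',L)$ are both admissible, then $I(f,L)=I(f',L)$.
\end{prop}

\begin{proof}
Let $M=L\cup B\cup B'$, and use primes for the quantities attached to $f'$.
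By Lemma~\ref{lem:compatible}, the two fibrations of $Y_M$ have a common Euler class $\eu$ and a common count $\tPhi_M$.
By Lemma~\ref{lem:rational} and \eqref{eq:torres}, the denominators of $\tPhi_M$ stay nonzero when all the variables of $B\cup B'$ are set to $1$.

Apply Lemma~\ref{lem:filling} to the fibration $\arg f$ of $Y_{L\cup B}$ and the link $B'$.
It gives $\eu_f=\eu+\eta[B']$ and
\[
\tPhi_{L\cup B}=(-\eta)^{|B'|}\,q^{-\frac12(\eta\lk(\eu,B')+\Lambda(B'))}\;T_{B'}\tPhi_M,
\]
which is an identity between series with rational coefficients.
To evaluate $\lk(\eu,B')$ we use the other fibration.
A fiber of $\arg f'$ in $Y_M$ is a page of $f'$ with $\lk(L,B')+\eta\lk(B,B')$ disks removed.
So \eqref{eq:PH} gives
\[
\lk(\eu,B')=\chi'-\lk(L,B')-\eta\lk(B,B').
\]
Substitute these identities into \eqref{eq:I}.
The terms $\eta\lk(L,B')$ cancel, and by \eqref{eq:Tprops} we obtain
\[
I(f,L)=\eta^{|B'|}(-q)^{-\lambda}\,q^{-\frac12(\chi+\eta\chi')}\cdot\Theta,
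\]
where
\[
\Theta=(-1)^{|M|}\,q^{\frac12\left(1-\Lambda(L)-\Lambda(B)-\Lambda(B')+\lk(B,B')-\lk(\eu,L)\right)}\;T_{B\cup B'}\tPhi_M .
\]

Properties (1)--(3) of Proposition~\ref{prop:move} are symmetric in $f$ and $f'$, and so is $\Theta$.
It therefore suffices to check that
\begin{equation}\label{eq:check}
\eta^{|B'|}(-q)^{-\lambda}q^{-\frac12(\chi+\eta\chi')}=\eta^{|B|}(-q)^{-\lambda'}q^{-\frac12(\chi'+\eta\chi)}.
\end{equation}
For a Markov arc the two open books are isotopic, and \eqref{eq:check} is clear.
For a positive plumbing, $\eta=1$ and $\lambda'=\lambda$, and it is clear again.
For a negative plumbing, $\eta=-1$, $\chi'=\chi-1$ and $|B'|=|B|\pm1$, while $\lambda'=\lambda+1$ by Theorem~\ref{thm:lambda}.
Both sides then equal $(-1)^{|B|+1}(-q)^{-\lambda}q^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
A Markov stabilization raises one of the numbers $\lk(L,B_j)$ by one and leaves the others alone.
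So it preserves admissibility, and by Propositions~\ref{prop:move}(4) and~\ref{prop:invariance} it preserves $I$.

Next we claim that, given an admissible pair $(f,L)$, any Hopf plumbing of $f$ is the open book of an admissible pair with the same link type and the same value of $I$.
Move the plumbing arc off the finitely many points where $L$ meets its page, and fix a box $Q$ as in Lemma~\ref{lem:model}.
Outside $Q$, the new binding $B'$ is a push-off of $B$, as close to $B$ as we wish.
Each component $B_j'$ runs along some part of $B\setminus Q$.
The box meets the opposite page $\{f\leq0\}$ in two half-disks at its boundary, whose complement is connected.
Hence that page contains a Markov arc, disjoint from $Q$, from this part of $B$ to $L$.
Stabilizing $L$ along it raises $\lk(L,B_j')$ by one and does not change the other numbers $\lk(L,B_i')$.
After enough such stabilizations, which preserve $I(f,L)$, the pair $(f',L)$ given by Proposition~\ref{prop:move} is admissible.
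The claim now follows from Proposition~\ref{prop:invariance}.

Now take any two admissible pairs with the same link type.
By Theorem~\ref{thm:GG} their open books have a common stabilization.
Plumbing further along arcs that join different boundary components, we may assume that its binding is connected.
By the claim, we can replace the two pairs by closed braids in this one open book without changing either value of $I$.
All closed braids in it are admissible, so Theorem~\ref{thm:Markov} shows that the two values agree.

Thus $I(f,L)$ depends only on the link type.
For the unknotted binding it equals $Z_L$, by Corollary~\ref{cor:axis}.
\end{proof}

\subsection{From a fibration to an open book}

To apply Theorem~\ref{thm:C} to a given fibration of $Y_L$, we take for the binding a cable of $L$ itself.

\begin{lem}\label{lem:cable}
Let $\pi$ be a fibration of $Y_L$ that has positive degree $p_j$ on the meridian of each component $L_j$.
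There is an admissible pair $(f,L)$, with binding $B$, such that $d\pi>0$ along $B$ and the fibrations $\pi$ and $\arg f$ of $Y_{L\cup B}$ are compatible.
If all $p_j=1$, then $f$ is isotopic to the open book $(L,\pi)$.
\end{lem}

\begin{proof}
A fibration of a torus over the circle is linear after an isotopy.
So we can extend $\pi$ to $S^3\setminus L$ and write $\pi=\arg f_0$, where $f_0:S^3\to\mathbb{C}$ vanishes only on $L$ and
\[
f_0=\zeta^{p_j}e^{ib_jt}
\]
near $L_j$, for some $b_j\in\mathbb{Z}$.
Here $(\zeta,t)\in D^2\times\mathbb{R}/2\pi\mathbb{Z}$ are positively oriented coordinates in which $L_j=\{\zeta=0\}$ is oriented by $t$.
Let $\rho(|\zeta|)$ be a cutoff function equal to $1$ near $L$.
For a positive integer $N$, and then a sufficiently small $\varepsilon>0$, put
\[
f=f_0-\varepsilon\rho\,e^{iNt},\qquad\alpha_s=(1-s)\,d\pi+s\,d\arg f.
\]

Outside the interior of $\{\rho=1\}$, the function $f$ is $C^1$-close to $f_0$, so neither $f$ nor $\alpha_s$ vanishes.
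Inside it, put $u=e^{-iNt}f_0$.
Then $(u,t)$ are local coordinates off $L$, the zero set of $f$ is $B=\{u=\varepsilon\}$, and
\[
\alpha_s=N\,dt+(1-s)\,d\arg u+s\,d\arg(u-\varepsilon).
\]
The field $\partial_t$ taken at constant $u$ satisfies $\alpha_s(\partial_t)=N$.
It is positively tangent to $B$, and it is tangent to the tori $|u|=\text{const}$ around $L$ and $|u-\varepsilon|=\text{const}$ around $B$.
On $L$ we have $f=-\varepsilon e^{iNt}$.
Hence $f$ is an open book, $L$ is a closed braid for it, $d\pi>0$ along $B$, and the two fibrations are compatible.

A component of $B$ near $L_j$ is a torus curve of direction $p_j\,\partial_t+(N-b_j)\,\partial_{\arg\zeta}$ in the coordinates $(\zeta,t)$.
Its linking number with $L$ is positive once $N$ is large, so the pair is admissible.
If all $p_j=1$, letting $\varepsilon$ tend to zero gives an isotopy of open books from $f$ to $f_0$.
\end{proof}

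\begin{proof}[Proof of Theorem~\ref{thm:A}]
First let $\pi$ be any fibration as in Lemma~\ref{lem:cable}.
Then $\Delta_L\neq0$; this is automatic for a knot, and otherwise it is part of Lemma~\ref{lem:rational}.
Take the open book $f$ of Lemma~\ref{lem:cable}, with page of Euler characteristic $\chi$ and Hopf invariant $\lambda$.
The two fibrations of $Y_{L\cup B}$ have a common Euler class $\eu_f$ and a common count $\tPhi_{L\cup B}$.
Lemma~\ref{lem:filling}, applied to $\pi$, gives
\[
\tPhi_{L,\pi}=(-1)^{|B|}\,q^{-\frac12(\lk(\eu_f,B)+\Lambda(B))}\;T_B\tPhi_{L\cup B}.
\]
By Lemma~\ref{lem:rational} and \eqref{eq:torres}, the operator $T_B$ may equally be applied to the rational functions.
Comparing with Theorem~\ref{thm:C}, we find
\begin{equation}\label{eq:general}
Z_L=(-1)^{|L|}(-q)^{-\lambda}\,q^{\frac12\left(1-\chi-\Lambda(L)+\lk(\eu_f,B)-\lk(\eu_f,L)\right)}\;\tPhi_{L,\pi}.
\end{equation}

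Now let $L$ be a fibered link, so that all $p_j=1$.
Then $\chi$ and $\lambda$ are those of $L$.
In $Y_{L\cup B}$, a fiber of either fibration is a copy of $\Sigma$ with $\lk(L,B)$ disks removed.
By \eqref{eq:PH},
\[
\lk(\eu_f,B)=\chi-\lk(L,B)=\lk(\eu_f,L).
\]
So \eqref{eq:general} is the asserted formula.
For a knot, $b_1(\Sigma)=2g$, and $x^{\eu}=x^{1-2g}$ by \eqref{eq:PH}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Add to $d\pi$ a small closed form whose periods are rational multiples of the length of the circle, and rescale.
This gives a compatible fibration, and every rational ray near the class of $d\pi$ arises in this way.
By Lemma~\ref{lem:compatible} we may therefore assume that $\pi$ has nonzero degree on every meridian.
Let $L^\pi$ be $L$ reoriented so that these degrees are positive.
Then \eqref{eq:general} gives
\begin{equation}\label{eq:oriented}
Z_{L^\pi}=\pm q^r\,\tPhi_{L,\pi}\qquad\text{for some }r\in\tfrac12\mathbb{Z},
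\end{equation}
where monomials on both sides are read as elements of $\frac12H_1(Y_L)$.

It remains to compare $Z_{L^\pi}$ with $Z_L$.
Present $L$ as a closed braid with axis $A$.
The fibration of $Y_{L\cup A}$ by punctured disks has degree zero on the meridians of $L$.
So it has a compatible perturbation that is positive on all the meridians of $L^\pi\cup A$.
Applying \eqref{eq:oriented} to that perturbation shows that $Z_{L^\pi\cup A}$ equals $\tPhi_{L\cup A}$ up to a factor $\pm q^{r'}$.
Now apply $T_A$, which does not depend on the orientation of $L$.
By Lemma~\ref{lem:remove} and Corollary~\ref{cor:axis}, $Z_{L^\pi}$ equals $Z_L$ up to a factor of the same form.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{thm:A},
\[
\MMR_K=(-1)^\lambda\,q^{g-\lambda}\,x^g\,\frac{\Phi_K}{1-x},\qquad\Phi_K\in1+x\,\mathbb{Z}[q^{\pm1}][[x]].
\]
This gives (1) and the leading term in (2).
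At $\hbar=0$ it shows that $\Delta_K$ has lowest term $(-1)^\lambda x^{-g}$.
Multiplying the coefficient of $\hbar^d$ by $\Delta_K^{2d+1}$ gives the formula for $P_d$.
\end{proof}

\begin{rmk}
A Laurent polynomial in $q^{1/2}$ is determined by its expansion in $\hbar$.
So any series in $x$ with Laurent polynomial coefficients that resums the $\pi$-expansion of $Z_L$ equals $\pm q^r\tPhi_{L,\pi}$ exactly.
Convergent inverted state sums are such resummations, by \cite{ParkInv} and by the main theorem of \cite{PS}.
In the language of \cite{PS}, the $\pi$-expansion is the expansion at the vertex of the Newton polytope of $\Delta_L$ where the degree is smallest.
This gives the agreement with $\widehat Z$, and with the series of \cite{PS}, asserted in the introduction.
\end{rmk}

\begin{eg}
For the right-handed trefoil and the figure-eight knot, $(g,\lambda)$ is $(1,0)$ and $(1,1)$ respectively.
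The monomials in Theorem~\ref{thm:A} are $-qx^{1/2}$ and $x^{1/2}$, as found by direct computation in \cite[\S3.4]{Park}.
For the positive and negative Hopf links, $\tPhi=1$ and $(\Lambda,\lambda)$ is $(1,0)$ and $(-1,1)$, so the theorem gives $Z_L=1$ and $Z_L=-1$.

To illustrate Theorem~\ref{thm:B}, take the torus link $T(2,4)$, which is the closure of $\sigma_1$ together with its axis.
By \eqref{eq:weights} and \eqref{eq:euleraxis}, the fibration by punctured disks has
\[
\tPhi=\sum_{a\geq0}(-1)^aq^{\frac{a(a+1)}2}(xz)^{a+\frac12}.
\]
The link is invertible, so the opposite fibration gives the same series in $(xz)^{-1}$.
That series is minus the sum of the same terms over $a<0$.
At each order in $\hbar$ the two series represent one rational function, because $\sum_{a\geq0}p(a)t^a=-\sum_{a<0}p(a)t^a$ as rational functions for every polynomial $p$.
\end{eg}

\end{document}
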